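\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\hypersetup{colorlinks=true,citecolor=blue,linkcolor=black}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbf P}
\newcommand{\LL}{\mathcal L}
\newcommand{\UU}{\mathcal U}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\err}{\mathsf{err}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}

\title{\bf Generic Uniqueness of Leray--Hopf Solutions to Forced Stochastic Fractional Navier--Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

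\begin{document}
\maketitle

\noindent\textbf{Abstract}:
In two settings, non-uniqueness of three-dimensional Leray--Hopf solutions is shown to be exceptional in the sense of Baire. For the Navier--Stokes equations and their hyperdissipative versions, we take any initial velocity in $L^2$ and any force in $L^1_tL^2_x$. We prove that a generic adapted transport noise, driven by one Brownian motion, makes the problem well posed with probability one on any given time interval. The solution is probabilistically strong, is pathwise unique among Leray--Hopf solutions, and satisfies the energy equality. For dissipation of small positive order on the torus no noise is needed. Every blow-up can be prevented by an arbitrarily small change of the force in $L^1_tL^2_x$, and for each smooth initial velocity the forces that produce non-uniqueness form a meagre set.

\medskip
\noindent\textbf{Keywords}: fractional Navier--Stokes equations, Leray--Hopf solutions, generic uniqueness, transport noise.

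\tableofcontents

\section{Introduction and Main Results}

The subject of this paper is the following system on $\mathbb D=\R^3$ or $\mathbb D=\T^3=(\R/2\pi\mathbb Z)^3$:
\begin{equation}\label{NS}
\left\{
\begin{aligned}
&{\rm d}u=\big(-\PP(u\cdot\nabla u)-D^\alpha u+f\big)\dd t+\PP(\sigma\cdot\nabla u)\circ{\rm d}B_t,\\
&\nabla\cdot u=0,\\
&u|_{t=0}=u_0.
\end{aligned}
\right.
\end{equation}
Here $D^\alpha=(-\Delta)^{\alpha/2}$, $\PP$ is the Leray projector, $B$ is a real Brownian motion, and $\sigma$ is divergence-free. The noise is of Stratonovich type and does not change the energy balance. The Navier--Stokes equations are the case $\alpha=2$.

\medskip
\noindent$\bullet$ {\bf Non-uniqueness and blow-up}

For $\sigma=0$, global weak solutions obeying the energy inequality go back to Leray \cite{Leray} and Hopf \cite{Hopf}. They are unique when $\alpha\ge5/2$ \cite{JLL}. Albritton, Bru\'e and Colombo \cite{ABC} found a force in $L^1_tL^2_x$ with two such solutions for $\alpha=2$, and Khor, Miao and Su \cite{KMS} covered $1<\alpha<5/2$. For $\alpha=2$ these forces are dense \cite{HZZ}. Chen, Dong and Zheng \cite{CDZ} showed that linear multiplicative noise does not remove the phenomenon. Unforced examples are given in \cite{HWY,HQSZ} for $\alpha=2$ and in \cite{CDD,DR} for $\alpha<2/3$.

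Blow-up in the presence of a force is proved in \cite{CMZ} for small $\alpha$ and in \cite{OAI} for $\alpha=2$. In the latter case the forces that produce it are again dense in $L^1_tL^2_x$ \cite{CCN}.

\medskip
\noindent$\bullet$ {\bf Generic solvability}

Density of bad forces does not say what happens for a typical force. Fursikov \cite{Fur} and Sohr and von Wahl \cite{SvW} proved that forces with a strong solution are dense in certain weak topologies, such as that of $L^s_tL^q_x$ with $2/s+3/q>4$. These topologies do not control the energy, so they do not yield generic uniqueness in the Leray--Hopf class. For the two-dimensional Euler equations, generic well-posedness in $L^2$ is due to P.-L.~Lions \cite{PLL} and Galeati \cite{G26}. Their argument starts from global regularity for smooth data, which is not available here.

\medskip
\noindent$\bullet$ {\bf Regularization by noise}

Transport noise restores uniqueness for linear transport equations \cite{FGP}. Whether it can do so for the three-dimensional Navier--Stokes equations is a long-standing question. Galeati \cite{G20} showed that small-scale transport noise acts as a viscosity. Flandoli and Luo \cite{FL} used this to suppress blow-up in the vorticity equation, for regular data, strong noise and probability close to one. See \cite{Ag} for recent progress in this direction. Almost sure results are known for superlinear noise that does not conserve energy, for instance \cite{HLL}.

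\medskip
The paper \cite{CDZ} asks which forces lead to non-uniqueness, whether the space of forces can be divided accordingly, and whether non-uniqueness survives perturbation. It proves survival under perturbations of the force that are subcritical at $t=0$. We study these questions in the topologies of the Leray--Hopf theory itself, and find that uniqueness is typical. For $\alpha\ge2$ we vary the noise. For small $\alpha$ we vary only the force.

\subsection{Main results}

Fix $T>0$ and a stochastic basis that satisfies the usual conditions and carries $B$. Put
\[
\mathcal F=L^1(0,T;L^2_{\rm div}),\qquad \mathcal E=C([0,T];L^2_{\rm div})\cap L^2(0,T;H^{\alpha/2}),\qquad \LL_\sigma u=\PP(\sigma\cdot\nabla u).
\]
Let $\Sigma$ be the space of progressively measurable processes $\sigma$ with values in the continuous, $2\pi$-periodic, divergence-free vector fields, such that
\[
\|\sigma\|_{L^4C}^4:=\int_0^T\|\sigma\|_\infty^4\dd t<\infty\quad\text{almost surely.}
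\]
It is complete for the metric $\E(1\wedge\|\sigma-\sigma'\|_{L^4C})$. The exponent $4$ makes the It\^o correction below meaningful in the energy class. When $\alpha<2$ we always take $\sigma=0$.

\begin{definition}\label{def-LH}
A Leray--Hopf solution with data $(u_0,f,\sigma)\in L^2_{\rm div}\times\mathcal F\times\Sigma$ is an adapted process $u$ with paths in $C_w([0,T];L^2_{\rm div})\cap L^2(0,T;H^{\alpha/2})$ that has the following two properties.

\noindent(1) For every divergence-free $\psi\in\bigcap_mH^m$, almost surely for all $t$,
\begin{align*}
\langle u(t)-u_0,\psi\rangle={}&\int_0^t\Big(\langle u\cdot\nabla\psi,u\rangle-\langle u,D^\alpha\psi\rangle+\langle f,\psi\rangle-\tfrac12\langle\LL_\sigma u,\LL_\sigma\psi\rangle\Big)\dd s\\
&-\int_0^t\langle u,\LL_\sigma\psi\rangle\dd B_s.
\end{align*}
(2) Almost surely, for all $t$,
\begin{equation}\label{EI}
\tfrac12\|u(t)\|^2+\int_0^t\|D^{\alpha/2}u\|^2\dd s\le\tfrac12\|u_0\|^2+\int_0^t\langle f,u\rangle\dd s.
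\end{equation}
The process may live on any extension of the basis on which $B$ is still a Brownian motion. Thus martingale solutions are included.
\end{definition}

\begin{definition}\label{def-WP}
Problem \eqref{NS} is well posed at $(u_0,f,\sigma)$ if:

\noindent(1) it has a Leray--Hopf solution $u$ on the original basis, with paths in $\mathcal E$ and with equality in \eqref{EI};

\noindent(2) every Leray--Hopf solution with these data equals $u$ almost surely;

\noindent(3) if $u_m$ are Leray--Hopf solutions whose data converge to $(u_0,f,\sigma)$, then $\|u_m-u\|_{\mathcal E}\to0$ in probability.
\end{definition}

\begin{theorem}\label{Thm-noise}
Let $\alpha\ge2$ and $\mathbb D=\R^3$ or $\T^3$. For every $u_0\in L^2_{\rm div}$ and every $f\in\mathcal F$, the set of $\sigma\in\Sigma$ such that \eqref{NS} is well posed at $(u_0,f,\sigma)$ contains a dense $G_\delta$ subset of $\Sigma$.
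\end{theorem}

In particular, an arbitrarily weak energy-conserving noise restores uniqueness, with probability one, for the data of \cite{ABC,HWY,HQSZ} and for those of \cite{KMS} with $\alpha\ge2$. To our knowledge, this is the first almost sure uniqueness theorem for Leray--Hopf solutions of the three-dimensional Navier--Stokes equations with transport noise and arbitrary finite-energy data.

\begin{theorem}\label{Thm-force}
There is an absolute constant $\alpha_0>0$ with the following property. Let $0<\alpha<\alpha_0$, $\mathbb D=\T^3$ and $\sigma=0$, and let $u_0$ be smooth and divergence-free.

\noindent(1) The smooth forces for which \eqref{NS} has a smooth solution on $[0,T]$ are dense in $\mathcal F$.

\noindent(2) The forces $f$ such that \eqref{NS} is well posed at $(u_0,f,0)$ contain a dense $G_\delta$ subset of $\mathcal F$.

\noindent Moreover, \eqref{NS} is well posed on a dense $G_\delta$ set of pairs $(u_0,f)\in L^2_{\rm div}\times\mathcal F$.
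\end{theorem}

In this range Theorem \ref{Thm-force} divides the space of forces in the sense of category: the forces with non-uniqueness, or with anomalous loss of energy, are meagre. The viscosity is fixed and the data are arbitrarily large. By \cite{CDD,DR}, the word ``generic'' cannot be removed from the last assertion.

\begin{remark}
Restriction to $[0,T]$ is a continuous open map on the corresponding spaces of data on $[0,\infty)$ with their local topologies. Intersecting over $T\in\mathbb N$ therefore gives generic well-posedness on $[0,\infty)$ in both theorems.
\end{remark}

\begin{remark}
The results have three limitations. In Theorem \ref{Thm-noise} the coefficient $\sigma$ is random and time-dependent, and the generic set depends on $(u_0,f)$. We do not prove the theorem for deterministic coefficients. Second, we do not claim that generic solutions are smooth. Third, $\alpha_0$ is small and is not computed. We do not prove generic uniqueness with respect to the force alone when $\alpha\ge\alpha_0$.
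\end{remark}

\subsection{Notations}

Tori carry the normalized Lebesgue measure. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $L^2$, and $\|\cdot\|_p$ for the norm of $L^p$. The coordinate vectors are $\mathbf e_1,\mathbf e_2,\mathbf e_3$, and $\partial_e=e\cdot\nabla$. For a function of a periodic variable $s\in\T$, the symbol $\langle\cdot\rangle$ is its mean, $\partial_s^{-1}$ is the primitive of mean zero, and $D_s^\alpha=(-\partial_s^2)^{\alpha/2}$. The quadratic Wasserstein distance between laws on $\R$ is $\mathcal W$. For functions, $\mathcal W$ denotes the distance between their laws.

\subsection{Main steps and propositions}

As in \cite{PLL,G26}, the Baire argument rests on a weak--strong estimate. Call a process $V$ \emph{regular} if $V=V(0)+\int a\dd t+\int b\dd B$ with divergence-free terms, where $V(0)\in H^m$ is deterministic, $a\in L^1_tH^m$ and $b\in L^2_tH^m$ for every $m$. Its errors $r=r_1+r_2$ and $\rho$ with respect to given data are defined by
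\begin{equation}\label{errors}
{\rm d}V=\big(-\PP(V\cdot\nabla V)-D^\alpha V+\tfrac12\LL_\sigma^2V+f+r\big)\dd t+(\LL_\sigma V+\rho)\dd B.
\end{equation}
The splitting of $r$ is progressively measurable and is regarded as part of $V$. Set
\begin{gather*}
\err(V)=\|V(0)-u_0\|+\|r_1\|_{L^1L^2}+\|r_2\|_{L^2H^{-1}}+\|\rho\|_{L^4L^2},\\
\mathsf N(V)=\int_0^T\big(\|V\|_6^4+\|\sigma\|_\infty^4\big)\dd t.
\end{gather*}
For $\alpha<2$ we require $\rho=r_2=0$ and put $\mathsf N(V)=\int_0^T\|\nabla V\|_\infty\dd t$ instead. For a Leray--Hopf solution we put $\err(u)=0$.

\begin{proposition}\label{prop-stab}
For all $M,\varepsilon>0$ there is $\delta=\delta(M,\varepsilon)\in(0,\varepsilon)$ with the following property. If $V$ is regular, and $u$ is regular or is a Leray--Hopf solution, then
\[
\mathbb P\big(\|u-V\|_{\mathcal E}>\varepsilon\big)\le\varepsilon+\mathbb P\big(\mathsf N(V)\ge M\text{ or }\err(V)\ge\delta\big)+\mathbb P\big(\err(u)\ge\delta\big).
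\]
\end{proposition}

The work lies in finding good approximate solutions for a dense set of data.

\begin{proposition}\label{prop-noise}
Let $\alpha\ge2$. Given $(u_0,f,\sigma_0)$ and $\varepsilon>0$, there is $M$ with the following property. For every $\delta>0$ there are $\sigma\in\Sigma$ and a regular process $V$ such that, with respect to the data $(u_0,f,\sigma)$,
\[
\mathbb P\big(\|\sigma-\sigma_0\|_{L^4C}<\varepsilon,\ \ \mathsf N(V)<M,\ \ \err(V)<\delta\big)>1-\varepsilon.
\]
\end{proposition}

We use the noise to produce an eddy viscosity, an idea taken from \cite{G20,FL}. The viscosity we produce is essentially $\nu=\theta\|\nabla v\|^2$, the law of Ladyzhenskaya \cite{Lad} and J.-L.~Lions \cite{JLL}. The energy identity then bounds a Serrin norm of $v$, and it also gives $\int\nu^2\dd t\le C\theta$. The second bound says that the noise is small in $\Sigma$.

\begin{proposition}\label{prop-force}
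There is $\alpha_0>0$ with the following property. Let $0<\alpha<\alpha_0$, let $u_0$ and $f$ be smooth and divergence-free on $\T^3$, and let $\varepsilon>0$. Then there is a smooth divergence-free $u$ on $\T^3\times[0,T]$ with $u(0)=u_0$ and
\[
\|\partial_tu+\PP(u\cdot\nabla u)+D^\alpha u-f\|_{L^1L^2}<\varepsilon.
\]
\end{proposition}

A small force cannot remove a fixed amount of energy from a cascade. It can, however, create a weak wave of high frequency, which the strain of the flow then amplifies. We keep this wave where the strain is largest. Its energy is bounded, and this bounds the time integral of the maximal strain. The energy it collects is dissipated by the viscosity.

We first carry this out for a relaxed system, in which the wave appears only through its Reynolds stress, as in the subsolutions of \cite{DLS}. We then show that an actual wave can be turned, reshaped and moved across the torus at arbitrarily small cost. The idea of joining parallel flows by a small force, through rearrangements and elastic collisions of layers, is due to Shnirelman \cite{Sh}. We prove the three-dimensional quantitative version that we need. The viscosity forbids sending the frequency to infinity at a fixed mean flow, so all bounds have to be polynomial.

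Sections 2 and 3 prove Propositions \ref{prop-noise} and \ref{prop-force} and are independent of each other. Section 4 proves Proposition \ref{prop-stab} and the theorems.

\section{Proof of Proposition \ref{prop-noise}}

By truncation and Fej\'er summation we may assume that $\sigma_0$ is a trigonometric polynomial in $x$ of fixed degree, bounded uniformly in $(t,\omega)$. Write $\LL_0=\LL_{\sigma_0}$. Let $P_N$ be $\PP$ composed with the Fourier cut-off to $|\xi|\le N$. We shall choose parameters $\theta\in(0,1)$, $N_0$, $N\ge N_0$, $\tau$ and $\lambda$, in this order.

\subsection{A reduced system}

Let $\Pi_j=I-\mathbf e_j\otimes\mathbf e_j$. For each of the six ordered pairs $p=(i,j)$ with $i\ne j$, put $Q_p(v)=\|\partial_i\Pi_jv\|^2$. Since $\sum_{j\ne i}|\Pi_ja|^2=|a|^2+|a_i|^2$, we have
\begin{equation}\label{coercive}
\sum_pQ_p(v)\ge\|\nabla v\|^2.
\end{equation}
Let $T/(6\tau)$ be an integer. Let $p(t)=(i(t),j(t))$ run cyclically through the six pairs, spending time $\tau$ on each. Define
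\[
\nu=(\theta\|\nabla v\|^2-1)_+,\qquad\chi=\min\{1,(2-2\theta\|\nabla v\|^2)_+\},\qquad\mathcal K=\chi P_N\LL_0.
\]
Note that $\chi\nu=0$. In the range of $P_N$ we solve
\begin{equation}\label{reduced}
{\rm d}v=\big(-P_N(v\cdot\nabla v)-D^\alpha v+\nu\,\PP\partial_i^2\Pi_jv+\tfrac12\mathcal K^2v+P_{N_0}f\big)\dd t+\mathcal Kv\dd B,
\end{equation}
with $v(0)=P_{N_0}u_0$. The coefficients are locally Lipschitz and $\mathcal K$ is skew-symmetric. Hence
\[
\frac12\frac{\rm d}{{\rm d}t}\|v\|^2+\|D^{\alpha/2}v\|^2+\nu Q_{p(t)}(v)=\langle P_{N_0}f,v\rangle.
\]
The solution is therefore global. Because $\alpha\ge2$,
\begin{equation}\label{red-energy}
\sup_t\|v\|^2+\int_0^T\big(\|\nabla v\|^2+\nu Q_{p(t)}(v)\big)\dd t\le C_0,
\end{equation}
where $C_0$ depends only on $\|u_0\|$, $\|f\|_{\mathcal F}$ and $T$.

Fix $\theta$ and $N$. The drift in \eqref{reduced} is bounded by $C+\|f(t)\|$ and the diffusion coefficient by $C$, uniformly in $\tau$. So $\E\|v(t)-v(s)\|\to0$ as $|t-s|\to0$, uniformly in $\tau$. Each $\nu Q_p(v)$ is a Lipschitz function of $v$ on bounded subsets of the range of $P_N$. It follows that
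\[
\int_0^T\nu\Big(Q_{p(t)}(v)-\frac16\sum_pQ_p(v)\Big)\dd t\to0\quad\text{in }L^1(\Omega)\text{ as }\tau\to0.
\]
By \eqref{coercive} and \eqref{red-energy}, the event
\[
\Omega_0=\Big\{\int_0^T(1+\nu)\|\nabla v\|^2\dd t\le6C_0+1\Big\}
\]
has probability tending to one as $\tau\to0$. We have $\nu\le\theta\|\nabla v\|^2\le1+\nu$, and $\chi\ne1$ implies $\theta\|\nabla v\|^2\ge1/2$. Thus on $\Omega_0$
\begin{equation}\label{three}
\int_0^T\|v\|_{H^1}^4\dd t\le\frac C\theta,\qquad\int_0^T\nu^2\dd t\le C\theta,\qquad|\{t:\chi\ne1\}|\le C\theta,
\end{equation}
with $C$ depending only on $C_0$ and $T$.

We also need a bound on second derivatives that is uniform in $N$. The commutator $\mathcal K_l=[\partial_l,\mathcal K]=\chi P_N(\partial_l\sigma_0\cdot\nabla)$ has order one. By skew-symmetry,
\[
\langle\partial_l\mathcal K^2v,\partial_lv\rangle+\|\partial_l\mathcal Kv\|^2=\langle\partial_l\mathcal Kv,\mathcal K_lv\rangle+\langle\mathcal K_l\mathcal Kv,\partial_lv\rangle\le C\|v\|_{H^1}\|v\|_{H^2}.
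\]
Apply It\^o's formula to $Y=1+\|v\|_{H^1}^2$. The term with $\nu$ is dissipative, and the nonlinear term is at most $C\|\nabla v\|^{3/2}\|v\|_{H^2}^{3/2}$. We obtain
\[
{\rm d}Y+c\|v\|_{H^2}^2\dd t\le gY\dd t+{\rm d}(\text{martingale}),\qquad g=C(1+\|f\|+\|\nabla v\|^4).
\]
Multiply by $\exp(-\int_0^tg)$, take expectations and use \eqref{three}. This gives
\begin{equation}\label{H2}
\E\Big[1_{\Omega_0}\int_0^T\|v\|_{H^2}^2\dd t\Big]\le C(\theta,N_0),\quad\text{uniformly in $N$ and $\tau$.}
\end{equation}

\subsection{The noise and the corrector}

For an integer $\lambda\ge2N+2$ put
\[
\sigma=\chi\sigma_0+\sigma_1,\qquad\sigma_1=2\sqrt\nu\,\sin(\lambda x_{j(t)})\,\mathbf e_{i(t)},\qquad\LL_1=\LL_{\sigma_1}.
\]
For each pair $p$ define
\[
w_p(t)=\int_0^te^{-(t-s)D^\alpha}b_p(s)\dd B_s,\qquad b_p=1_{\{p(t)=p\}}\LL_1v.
\]
Set $w=\sum_pw_p$ and $V=v+w$. Then $V$ is regular.

In this subsection constants may depend on all parameters except $\lambda$. Both $\sigma$ and $\|b_p\|$ are bounded by such a constant. For $p=(i,j)$, the spectrum of $w_p$ lies in the two balls of radius $N$ about $\pm\lambda\mathbf e_j$. There the semigroup is bounded by $e^{-t\lambda^2/4}$. The Burkholder and Bernstein inequalities give
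\begin{equation}\label{corr}
\begin{gathered}
\sup_t\E\|w_p(t)\|^8\le C\lambda^{-8},\\
\|w_p\|_\infty+\|\partial_iw_p\|\le C\|w_p\|,\qquad\|\nabla w_p\|\le C\lambda\|w_p\|.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem-corr}
As $\lambda\to\infty$,
\[
\E\int_0^T\|\LL_\sigma w\|^4\dd t\to0,\qquad\big\|\tfrac12\LL_1^2v-\nu\,\PP\partial_i^2\Pi_jv\big\|_{H^{-1}}\le C/\lambda.
\]
\end{lemma}

\begin{proof}
Fix $p=(i,j)$. At points $(t,\omega)$ where $p(t)=p$ and $\chi=0$, the field $\sigma$ is parallel to $\mathbf e_i$. There $\|\LL_\sigma w_p\|\le C\|w_p\|$, and \eqref{corr} applies.

At almost every other point, $b_p$ vanishes on an interval $[t-h,t]$, where $h=h(t,\omega)>0$ does not depend on $\lambda$. Indeed, $p(\cdot)$ is piecewise constant, and $\chi(t)>0$ forces $\nu=0$ near $t$ by continuity. Where one can take $h=h_1$, we have $\|w_p(t)\|\le e^{-h_1\lambda^2/4}\|w_p(t-h_1)\|$, so this set contributes $o(1)$. The measure of the remaining set tends to zero with $h_1$. Its contribution is small uniformly in $\lambda$, because $\E\|\LL_\sigma w_p\|^8\le C$. This proves the first claim.

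Near $\pm\lambda\mathbf e_j$ the symbol of $\PP$ is $\Pi_j+O(1/\lambda)$. So $\LL_1v=2\sqrt\nu\sin(\lambda x_j)\Pi_j\partial_iv$, up to an error which is $O(1/\lambda)$ in $L^2$ together with its $\partial_i$-derivative. Hence
\[
\tfrac12\LL_1^2v=\nu\,\PP\big[(1-\cos2\lambda x_j)\Pi_j\partial_i^2v\big]+O(1/\lambda)\quad\text{in }L^2.
\]
The oscillating part is $O(1/\lambda)$ in $H^{-1}$.
\end{proof}

\subsection{Choice of the parameters}

Since $\chi\nu=0$, we have $\LL_\sigma^2=\chi^2\LL_0^2+\LL_1^2$. Comparing \eqref{errors} with the equations for $v$ and $w$, we find $r_1=P_{N_0}f-f$, $r_2=r'+r''$ and $\rho=\rho'-\LL_\sigma w$, where
\begin{align*}
r'&=(\PP-P_N)(v\cdot\nabla v)+\tfrac12(\mathcal K^2-\chi^2\LL_0^2)v,\qquad\rho'=(\mathcal K-\chi\LL_0)v,\\
r''&=\PP\dv(V\otimes V-v\otimes v)+\big(\nu\,\PP\partial_i^2\Pi_jv-\tfrac12\LL_1^2v\big)-\tfrac12\LL_\sigma^2w.
\end{align*}
Using $L^{3/2}\subset H^{-1/2}$ and $\chi\|\nabla v\|\le\theta^{-1/2}$, we get
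\begin{equation}\label{gal}
\begin{gathered}
\|r'\|_{H^{-1}}\le CN^{-1/2}\|v\|_{H^1}^2+CN^{-1}\|v\|_{H^2},\\
\|\rho'\|\le C\min\{\theta^{-1/2},\,N^{-1}\|v\|_{H^2}\},
\end{gathered}
\end{equation}
with $C$ depending only on $\sigma_0$.

By \eqref{three}, $\|\sigma-\sigma_0\|_{L^4C}^4\le C\theta$ on $\Omega_0$. Fix $\theta$ so that this is less than $\varepsilon^4$. Then \eqref{three} gives a number $M$, independent of the remaining parameters, such that $\mathsf N(V)<M$ on $\Omega_0\cap\{\|w\|_{L^4L^6}\le1\}$.

Now let $\delta>0$ be given. Choose $N_0$ so that $\|P_{N_0}u_0-u_0\|+\|r_1\|_{L^1L^2}<\delta/3$. By \eqref{three}, \eqref{H2} and \eqref{gal}, we can choose $N$ so that, for every $\tau$,
\[
\mathbb P\big(\Omega_0\cap\{\|r'\|_{L^2H^{-1}}+\|\rho'\|_{L^4L^2}\ge\delta/3\}\big)<\varepsilon/3.
\]
Choose $\tau$ so that $\mathbb P(\Omega_0)>1-\varepsilon/3$. Finally, note that $\|\LL_\sigma^2w\|_{H^{-1}}\le\|\sigma\|_\infty\|\LL_\sigma w\|$. So \eqref{corr} and Lemma \ref{lem-corr} show that
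\[
\|r''\|_{L^2H^{-1}}+\|\LL_\sigma w\|_{L^4L^2}+\|w\|_{L^4L^6}\to0
\]
in probability as $\lambda\to\infty$. A large $\lambda$ completes the proof. \qed

\section{Proof of Proposition \ref{prop-force}}

\subsection{Conventions}

Let $\alpha\le1/4$. We take an integer $\lambda\to\infty$ and put
\[
n=\lambda^\alpha.
\]
Every object below may depend on $n$. We write $X=O_*(Y)$ if $|X|\le Cn^AY$. A number is \emph{tame} if it is $O_*(1)$. A function is tame if it and each of its derivatives are $O_*(1)$. A \emph{tolerance} is a number in $(0,1)$ with tame reciprocal.

The constants $C$ and the threshold for $n$ may depend on $u_0,f,T,\alpha$. The exponents $A$ may not: those in the conclusion of a lemma depend only on those in its hypotheses. A parameter is \emph{small}, or \emph{large}, if it is at most $n^{-A}$, or at least $n^A$, for a suitable $A$ determined by the earlier choices. In particular, since $\lambda=n^{1/\alpha}$, the condition ``$\lambda$ is large'' means $\alpha\le1/A$. Finitely many such conditions will occur, and they define $\alpha_0$.

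A \emph{path} on a time interval is a divergence-free field $u$ that is smooth on each of finitely many closed subintervals. It may jump between them. Given $a,b\in L^2$, not necessarily divergence-free, the \emph{cost} of $u$ as a path from $a$ to $b$ is
\[
\|u_{\rm initial}-a\|+\sum\|\text{jumps}\|+\|u_{\rm final}-b\|+\int\|\partial_tu+\PP(u\cdot\nabla u)+D^\alpha u-f\|\dd t.
\]
The \emph{Euler cost} is defined in the same way, without the terms $D^\alpha u-f$. Costs are subadditive under concatenation. To bound the integrand from above we may drop $\PP$ and add any gradient.

\subsection{The relaxed system}

Let $d_1,\dots,d_6$ be the vectors $(\mathbf e_a\pm\mathbf e_b)/\sqrt2$ with $a<b$. Each is orthogonal to a coordinate vector. The matrices $d_j\otimes d_j$ span the symmetric matrices, and their sum is $2I$.

\begin{lemma}\label{lem-model}
There are tame functions $v,c_1,\dots,c_6$ on $\T^3\times[0,T]$, with $\dv v=0$ and $c_j\ge n^{-5}$, that have the following property. Put $R=\sum c_j\,d_j\otimes d_j$, $K=\frac12\sum\int c_j\dd x$, and
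\[
G=\partial_tv+\PP\dv(v\otimes v+R)+D^\alpha v-f,\qquad\gamma=K'+\int R:\nabla v\dd x+2nK.
\]
Then
\[
\|v(0)-u_0\|+\sqrt{K(0)}+\int_0^T\Big(\|G\|+\frac{|\gamma|}{\sqrt K}\Big)\dd t\le\frac Cn.
\]
\end{lemma}

\begin{proof}
Let $\mathsf J$ be convolution with an even, nonnegative mollifier at scale $\ell=n^{-A_0}$. The absolute constant $A_0$ is fixed in Step 3. For divergence-free $w$ put $v=\mathsf Jw$ and
\[
s_j=-d_j\cdot\partial_{d_j}v,\qquad\mathcal Z=\frac16\sum_j\int e^{s_j},\qquad\pi_j=\frac{e^{s_j}}{6\mathcal Z},\qquad\Gamma=\sum_j\int\pi_js_j.
\]
Consider the following system for $w$ and a scalar $a(t)$:
\begin{equation}\label{model}
\left\{
\begin{aligned}
&\partial_tw+\PP\Big[v\cdot\nabla w+a^2\dv\sum_j(\mathsf J\pi_j)\,d_j\otimes d_j\Big]+D^\alpha w+n^2(w-v)=f,\\
&a'=(\Gamma/2-n)a+n^{-1},\\
&w(0)=u_0,\qquad a(0)=n^{-2}.
\end{aligned}
\right.
\end{equation}
Testing with $w$ gives
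\begin{equation}\label{w-energy}
\frac12\frac{\rm d}{{\rm d}t}\|w\|^2+a^2\Gamma+\|D^{\alpha/2}w\|^2+n^2\langle w-v,w\rangle=\langle f,w\rangle.
\end{equation}
Here $\langle w-v,w\rangle\ge0$. Adding $(a^2)'=a^2\Gamma-2na^2+2a/n$, we get $\|w\|+|a|\le C$.

The coefficients in \eqref{model} depend on $w$ only through $v$, and all spatial derivatives of $v$ are controlled by $\|w\|$. Galerkin approximation and $H^m$ estimates therefore give a global smooth solution, exactly as for Leray's mollified equation.

\medskip\noindent{\bf Step 1: the strain.}
We have $\sum s_j=-2\dv v=0$. Two applications of Jensen's inequality give
\[
\Gamma=\log\mathcal Z+\sum_j\int\pi_j\log(6\pi_j)\ge\log\mathcal Z\ge0.
\]
In particular $a\ge n^{-2}$. The $s_j$ are Lipschitz with constant $C\ell^{-7/2}$, so
\begin{equation}\label{Zlow}
\log\mathcal Z\ge\max_{j,x}s_j-\tfrac{21}2\log(1/\ell)-C.
\end{equation}
Let $\mathsf S=\|\nabla v+\nabla v^T\|_\infty$. The $s_j$ determine the symmetric gradient and sum to zero, so $\mathsf S$ is at most an absolute constant times $\max_{j,x}s_j$. By \eqref{Zlow}, this maximum is at most $\Gamma+n$ for large $n$. The equation for $a$ gives $\Gamma\le2n+2(\log a)'$, and $n^{-2}\le a\le C$. Hence
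\begin{equation}\label{strain}
\int_{t_1}^{t_2}\mathsf S\dd t\le C_1\big(n(t_2-t_1)+\log n\big).
\end{equation}
The constant $C_1$ is absolute and does not depend on $A_0$.

\medskip\noindent{\bf Step 2: the enstrophy.}
Test \eqref{model} with $-\Delta w$. The stress contributes
\[
a^2\sum_j\int\nabla\pi_j\cdot\nabla s_j=a^2\sum_j\int\pi_j|\nabla s_j|^2\ge0
\]
to the left side. The transport term involves only the symmetric part of $\nabla v$. Also $\|\nabla v\|\le\mathsf S$. Thus
\[
\frac{\rm d}{{\rm d}t}\|\nabla w\|\le(\mathsf S-n^2)\|\nabla w\|+n^2\mathsf S+C.
\]
By \eqref{strain}, $\exp\int_{t_1}^{t_2}(\mathsf S-n^2)\le n^{C_1}$. So $\|\nabla w\|\le n^{C_2}$ with $C_2=C_1+4$, and $\|w-v\|\le\ell n^{C_2}$.

\medskip\noindent{\bf Step 3: the errors.}
Fix $A_0=2C_2+20$. Apply $\mathsf J$ to \eqref{model} and put $R_0=a^2\sum(\mathsf J^2\pi_j)d_j\otimes d_j$. With $R_0$ in place of $R$, the error is
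\[
G=\PP\big[v\cdot\nabla\mathsf Jw-\mathsf J(v\cdot\nabla w)\big]-n^2\mathsf J(w-v)+\mathsf Jf-f.
\]
The commutator is at most $\ell\|\nabla v\|_\infty\|\nabla w\|$ in $L^2$. By interpolation and Korn's inequality in $L^{18}$,
\[
\|\nabla v\|_\infty\le C\|\nabla v\|_{18}^{6/7}\|\nabla^2v\|_\infty^{1/7}\le C\ell^{-1/2}(1+\mathsf S).
\]
Hence $\int_0^T\|G\|\dd t\le\ell^{1/2}n^{C_2+3}=n^{-7}$.

Let $m=-\int R_0:\nabla v-a^2\Gamma$. Subtract \eqref{w-energy} from the energy identity for $v$. This gives
\[
m=\frac12\frac{\rm d}{{\rm d}t}\big(\|w\|^2-\|v\|^2\big)+\big\langle D^\alpha(w+v)+n^2w-f,\,w-v\big\rangle+\langle G,v\rangle.
\]
So $|\int_0^tm|\le n^{-6}$ for all $t$. Let $\eta'+2n\eta=m$ with $\eta(0)=0$. An integration by parts gives $|\eta|\le2n^{-6}$. Define
\[
c_j=a^2(\mathsf J^2\pi_j+1/6)+\eta/3.
\]
Then $c_j\ge n^{-5}$ and $K=a^2+\eta$. The difference $R-R_0$ is a multiple of $I$, so $G$ is unchanged. Substitution gives $\gamma=2a/n\le4\sqrt K/n$. The stated estimate follows.

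It remains to check tameness. Spatial derivatives of $v$ are $O_*(1)$ because $\|w\|\le C$. By \eqref{Zlow}, $\pi_j=O_*(1)$. Each derivative of $\pi_j$ is $\pi_j$ times a polynomial in derivatives of the $s_i$ and in $\pi$-averages of such polynomials. Differentiating \eqref{model} now shows by induction that $\|\partial_t^lw\|_{H^{-l}}+|a^{(l)}|=O_*(1)$ for each $l$. So $v$ and the $c_j$ are tame.
\end{proof}

\subsection{Joining shear flows}

A \emph{link} is a path of mean zero on a flat torus $\R^3/\Lambda$ with the following bounds. The field, the duration and the number of pieces are tame, and $\Lambda$ has a tame basis with a tame dual basis. The vector potential and the pressure of a link are then tame.

A \emph{chain} is a tame number of links, each starting from the state at which the previous one ends. States are viewed as fields on $\R^3$, so the lattices may differ. The cost of a chain is the sum of the Euler costs of its links. We write $A\leadsto A'$ if, for every tolerance $\varepsilon$, some chain from $A$ to $A'$ has cost at most $\varepsilon$.

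We will run many chains at the same time, so all statements in this subsection are about families. Every object may depend on an index, and all bounds are uniform in it. \emph{The partition of time does not depend on the index. In the cost, each norm is replaced by its supremum over the index before we sum or integrate in time.} No regularity with respect to the index is required.

The relation $\leadsto$ is invariant under rotations of $\R^3$. It is also invariant under $U\mapsto\kappa^{-1}U(\kappa z,t)$ for $\kappa\in[1/2,2]$, a symmetry that does not change time.

\begin{lemma}\label{lem-rearr}
Let $\vartheta_0,\vartheta_1$ be tame functions of mean zero on $\T^2$ with $\mathcal W(\vartheta_0,\vartheta_1)\le\omega$, and let $\varepsilon$ be a tolerance.

\noindent(1) There are tame $\vartheta(y,t)$ and $Z(y,t)$ on $\T^2\times[0,1]$, of mean zero in $y$, such that
\begin{gather*}
\dv Z=0,\qquad\partial_t\vartheta+Z\cdot\nabla\vartheta=0,\qquad|\vartheta|\le\|\vartheta_0\|_\infty,\\
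\|\vartheta(0)-\vartheta_0\|\le\varepsilon,\qquad\|\vartheta(1)-\vartheta_1\|\le\omega+\varepsilon.
\end{gather*}
(2) Let $\xi_1,\xi_2$ be orthogonal to a unit vector $e$, with $|\xi_i|$ and $1/|\xi_1\times\xi_2|$ tame. Put $y=(\xi_1\cdot z,\xi_2\cdot z)$. Then some link from $\vartheta_0(y)e$ to $\vartheta_1(y)e$ has cost at most $\omega+3\varepsilon$.
\end{lemma}

The proof is given in Appendix \ref{app-1}. Lemma \ref{lem-rearr} preserves the distribution of velocities. The next lemma changes it.

\begin{lemma}\label{lem-rot}
Let $\theta$ be tame with mean zero on $\T$, and let $e^0,e^1$ be unit vectors orthogonal to $\mathbf e_3$. Then $\theta(z_3)e^0\leadsto\theta(z_3)e^1$.
\end{lemma}

\begin{proof}
We turn the flow slowly, using the Reynolds stress of a weak auxiliary wave. Let $h_0$ be a small tolerance with $1/h_0\in\mathbb N$, and put $\tau=h_0^4$. Choose $h\in[h_0,4h_0]$ so that the unit vector $e(t)\in\R^2$ with $\dot e=h^2e^\perp$ turns from $e^0$ to $e^1$ in time $h_0^{-2}$. Let $q$ be a tame odd function on $\T$ with $|q|\le1$ and $\|1-q^2\|\le h_0$.

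Divide $[0,h_0^{-2}]$ into cycles of length $\tau$. For each cycle choose a tame $k\in\mathbb Z^2\setminus\{0\}$ such that $d=k/|k|$ satisfies $|d-e(t)|\le C\tau$ on the cycle. We define $\vartheta(y,t)$ and $Z(y,t)$ on the cycle in four stages.
\begin{itemize}
\item[(A)] For time $\tau/2-\tau^2$, let $\vartheta=q(k\cdot y)$ and $Z=0$.
\item[(R)] For time $\tau^2$, pass to $q(k^\perp\cdot y)$ by Lemma \ref{lem-rearr}(1), with tolerance $\tau^2$ and time rescaled.
\item[(B)] For time $\tau/2-\tau^2$, let $\vartheta=q(k^\perp\cdot y)$ and $Z=0$.
\item[(R)] For time $\tau^2$, pass in the same way to the first profile of the next cycle.
\end{itemize}
All these profiles have the same law. Let $1_B$ be the indicator of the stages (B), and solve $\dot\zeta=e-2d\,1_B$ with $\zeta(0)=0$. Each cycle changes $\zeta$ by $O(\tau^2)$, so $|\zeta|\le Ch^2$.

Primes denote derivatives in $z_3$. Let $\Theta''=\theta$ with $\Theta$ periodic of mean zero, and put
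\[
g=\theta-h^2\Theta,\qquad\Psi=-\Theta e^\perp+g\zeta,\qquad\text{so that}\qquad\partial_t\Psi=\theta e-2gd\,1_B.
\]
For a large tame integer $\mu$ set $y=\mu\big((z_1,z_2)-\Psi(z_3,t)\big)$ and
\[
U=(\theta e,0)+h\,\vartheta(y,t)\,(\Psi',1)+\mu^{-1}(Z(y,t),0).
\]
This field is divergence-free, because $(\Psi',1)\cdot\nabla y=0$. It has mean zero, because $y$ is uniformly distributed for fixed $z_3$.

Let $D_t=\partial_t+U\cdot\nabla$. Then $D_ty=2\mu gd\,1_B+Z$. Since $k^\perp\cdot d=0$, we have $D_t[\vartheta(y,t)]=0$ in every stage. Therefore
\[
D_tU=\Big(h^2(1-\vartheta^2)\theta e^\perp+h^2\vartheta^2g''\zeta+2h\vartheta(\theta'e-g'd\,1_B),\ 0\Big)+O_*(\mu^{-1}).
\]
In the stages (A) and (B) the first two terms are $O_*(h^3)$ in $L^2$. In stage (B) so is the third, since $\theta'e-g'd=\theta'(e-d)+h^2\Theta'd$. In stage (A) we subtract the gradient
\[
\nabla\Big[\frac{2h\theta'}{\mu|k|}(\partial_s^{-1}q)(k\cdot y)\Big]=2h\vartheta\theta'\,(d,-d\cdot\Psi')+O_*(\mu^{-1}).
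\]
Here $d\cdot\Psi'=-\Theta'd\cdot e^\perp+g'd\cdot\zeta=O_*(h^2)$, so the remainder is again $O_*(h^3)$. The stages (R) occupy a fraction $2\tau$ of the time and have residual $O_*(h)$.

There are $O(h^{-6})$ jumps, each of size $O_*(h\tau^2)$. The errors at the two ends are $O_*(h)$. In these bounds we have left out the terms $O_*(\mu^{-1})$, and the remaining exponents depend only on $\theta$. The cost is therefore $O_*(h)$ once $\mu$ is large. This is below any given tolerance when $h_0$ is small.
\end{proof}

A \emph{wave} is a triple $(\theta,\phi,b)$ on $\T^3$ with the following properties:
\begin{itemize}
\item $\theta(x,s)$ is tame and $\langle\theta\rangle=0$;
\item $\phi:\T^3\to\T$ has a tame gradient, and $1/2\le|\nabla\phi|\le2$;
\item $b$ is a tame unit vector field orthogonal to $\nabla\phi$.
\end{itemize}
At an integer frequency $\mu$ it defines the field $\theta(x,\mu\phi(x))b(x)$. Its \emph{energy density} is $\frac12\langle\theta^2\rangle$. Its \emph{frozen flows} at $x$ are the shear flows $z\mapsto\theta(x,s+\nabla\phi(x)\cdot z)b(x)$, $s\in\T$.

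\begin{lemma}\label{lem-glue}
Let $v(x)$ be tame and divergence-free, and let $(\theta^i,\phi^i,b^i)$, $i=0,1$, be waves. Suppose that $A^0\leadsto A^1$ for the family of all pairs of their frozen flows at a common point. For every tolerance $\varepsilon$ there is a tame $S$ with the following property. For each large integer $\mu$, some path of duration $S/\mu$ leads from $v+\theta^0(x,\mu\phi^0)b^0$ to $v+\theta^1(x,\mu\phi^1)b^1$, with cost and Euler cost at most $\varepsilon$. If $\mu$ is tame and $v$ has mean zero, this path is a link.
\end{lemma}

\begin{proof}
Take chains of cost at most $\varepsilon/20$, with common duration $S$. Let $L$ be large and tame, and larger than the diameters of the fundamental cells of their lattices. Tile $\T^3$ by cubes $Q$ of side $L/\mu$, changing $L$ by a factor at most two if necessary.

Let $x_Q$ be the centre of $Q$ and $v_Q=v(x_Q)$. Let $U=\curl\Psi$, with pressure $P$, be the chain between the frozen flows at $x_Q$ with phases
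\[
s^0=\mu\phi^0(x_Q),\qquad s^1=\mu\phi^1(x_Q)+S\,v_Q\cdot\nabla\phi^1(x_Q).
\]
Let $\chi$ be a cut-off supported in $(-L/2,L/2)^3$, with bounded derivatives, equal to one outside a boundary layer of width one. On $Q$ put
\[
u=v+w,\qquad w=\curl_z\big[\chi(z)\Psi(z-t'v_Q,t')\big],\qquad z=\mu(x-x_Q),\quad t'=\mu t,
\]
and use the pressure $\chi(z)P(z-t'v_Q,t')$.

Where $\chi=1$, the Euler residual of $v_Q+w$ is $\mu$ times that of the chain, by Galilean invariance. The average of a nonnegative periodic function over a cube of side $L$ is at most $27$ times its mean. So the residuals, jumps and end errors of the chains contribute at most $\sqrt{27}\,\varepsilon/20<\varepsilon/2$. Here we use that the supremum over the index is taken before integrating in time.

The boundary layers have relative volume $O(1/L)$. In them the residual is $O_*(\mu)$ and the jumps are $O_*(1)$. They contribute $O_*(L^{-1/2})$.

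The remaining terms of the residual are $(v-v_Q)\cdot\nabla w=O_*(L)$, the terms $(v+w)\cdot\nabla v+D^\alpha v-f=O_*(1)$, and $D^\alpha w$. The last one satisfies $\|D^\alpha w\|\le\|w\|^{1-\alpha}\|\nabla w\|^\alpha=O_*(\mu^{1/4})$. Together they contribute $O_*(L/\mu+\mu^{-3/4})$.

Finally, on $Q$ the frozen flows, translated as above, differ from the two waves by $O_*(L^2/\mu)$. None of these exponents depends on $L$ or $\mu$. Choose $L$ large, and then $\mu$ large.
\end{proof}

\begin{lemma}\label{lem-shear}
For $i=0,1$, let $\theta^i$ be tame with mean zero on $\T$, let $1/2\le|\xi^i|\le2$, and let $e^i\perp\xi^i$ be a unit vector. If $\|\theta^0\|=\|\theta^1\|$, then $\theta^0(\xi^0\cdot z)e^0\leadsto\theta^1(\xi^1\cdot z)e^1$.
\end{lemma}

\begin{proof}
Choose a unit vector $e$ orthogonal to $\xi^0$ and $\xi^1$. Choose a unit vector $\xi\perp e$ at an angle of at least $\pi/4$ to both lines $\R\xi^i$. Lemma \ref{lem-rot} turns $e^0$ into $e$. Lemma \ref{lem-rearr}(2) changes $\xi^0$ into $\xi$ and then into $\xi^1$. Lemma \ref{lem-rot} turns $e$ into $e^1$. It remains to prove $\theta^0(z_3)\mathbf e_1\leadsto\theta^1(z_3)\mathbf e_1$.

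\medskip\noindent{\bf Step 1: reflections.}
Let $\vartheta$ be tame with mean zero on $\T^2$. Let $\bar\vartheta(y_1)$ be its mean in $y_2$, and put $\vartheta^*=2\bar\vartheta-\vartheta$. Apply Lemma \ref{lem-glue} with $v=\bar\vartheta(x_3)\mathbf e_1$, phase $x_2$, direction $\mathbf e_1$, and profiles $\pm(\vartheta-\bar\vartheta)(x_3,s)$. Its hypothesis holds: Lemma \ref{lem-rot} reverses the sign of a shear flow, and Lemma \ref{lem-rearr}(2) shifts its phase. We obtain a link, of cost below any given tolerance, from $\vartheta(z_3,\mu z_2)\mathbf e_1$ to $\vartheta^*(z_3,\mu z_2)\mathbf e_1$. These two flows have the laws of $\vartheta$ and $\vartheta^*$.

Call a law on $\R$ \emph{simple} if it has mean zero and consists of a tame number of atoms at tame positions. A \emph{reflection} of a simple law $\mathfrak m'+\mathfrak m''$ replaces the part $\mathfrak m''$ by its mirror image about its own barycentre. Reflections are reversible.

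Represent $\mathfrak m'+\mathfrak m''$ by a step function $\vartheta$ as follows. On a strip $\{y_1\in I\}$ it depends only on $y_1$ and has distribution $\mathfrak m'$. On the complementary strip it depends only on $y_2$ and has distribution $\mathfrak m''$. Then $\vartheta^*$ has the reflected law. Mollification at a small scale makes $\vartheta$ tame, and changes $\vartheta$ and $\vartheta^*$ by less than any given tolerance.

Between successive reflections we use Lemma \ref{lem-rearr}(2). Trivial reflections can be inserted to make the number of links independent of the index. It is therefore enough to lead the laws of $\theta^0$ and $\theta^1$ to a common law, by a tame number of reflections and three changes that are small in $\mathcal W$.

\medskip\noindent{\bf Step 2: a common law.}
Let $E=\|\theta^i\|^2$, let $\beta=1+\sqrt E$, and let $\varepsilon$ be a small tolerance. Replace $\theta^i$ by its averages over short intervals, with error at most $\varepsilon$. Its law is now simple. Reflect one half of it. The result is symmetric, so it is a combination of the laws $[a]=\frac12(\delta_a+\delta_{-a})$, $a\ge0$.

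For $0<b\le a$ and $q=p(2a-b)/b$, the barycentre of $p\delta_a+q\delta_0$ is $b/2$. Two reflections thus give the exchange
\begin{equation}\label{exchange}
p[a]+q[0]\ \longleftrightarrow\ p[a-b]+q[b].
\end{equation}
With $a=2b$, read from right to left, it turns $4p[b]$ into $p[2b]+3p[0]$. Apply this $j$ times to all nonzero atoms, where $\beta/\varepsilon\le2^j\le2\beta/\varepsilon$. The mass away from $0$ is then at most $4^{-j}$. Round all speeds down to multiples of $\beta$. This changes the law by at most $\beta2^{-j}\le\varepsilon$.

Now apply \eqref{exchange} from left to right, with $b=\beta$ and $a\ge2\beta$, until all nonzero speeds equal $\beta$. This takes a tame number of steps. The second moment stays at most $E$, so the mass away from $0$ never exceeds $E/\beta^2<1$. Hence there is always enough mass at $0$ for the exchange.

The final law is $E'\beta^{-2}[\beta]+(1-E'\beta^{-2})[0]$, where $0\le\sqrt E-\sqrt{E'}\le2\varepsilon$. Replacing $E'$ by $E$ changes it by at most $(E-E')^{1/2}=O_*(\varepsilon^{1/2})$. The result is the same for $i=0$ and $i=1$.
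\end{proof}

Lemmas \ref{lem-glue} and \ref{lem-shear} together give the following. For large $\lambda$, any wave at frequency $\lambda$ on a tame background can be changed into any other wave with the same energy density. The duration is $O_*(1/\lambda)$ and the cost is below any given tolerance. We call this a \emph{reset}.

\subsection{Waves on a mean flow}

A \emph{density} is a function $k(x)>0$ such that $k$ and $1/k$ are tame. For a density $k$ and a tame divergence-free $v(x)$, put
\[
\UU(v,k)=v+2\sqrt k\,\sin(\lambda x_3)\,\mathbf e_1.
\]
The wave in $\UU(v,k)$ has energy density $k$, and
\begin{equation}\label{Ulip}
\|\UU(v,k)-\UU(v',k')\|\le\|v-v'\|+2\|(k-k')/\sqrt k\|.
\end{equation}
The next lemma is a short step of geometric optics for the Euler equations; compare \cite{FV,Che}.

\begin{lemma}\label{lem-step}
Let $v,k$ be as above. Let $\xi$ be a coordinate vector and $e\perp\xi$ a constant unit vector. Let $\theta(x,s)$ be tame, with $\langle\theta\rangle=0$ and $\langle\theta^2\rangle=2k$. Put
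\begin{align*}
\dot v&=f(t_0)-D^\alpha v-\PP\dv(v\otimes v+2k\,e\otimes e),\\
\dot k&=-v\cdot\nabla k-2k\,e\cdot\partial_ev-\tfrac12\partial_e\langle\theta^3\rangle-n\langle\theta D_s^\alpha\theta\rangle.
\end{align*}
If $\tau$ is a small tolerance and $\lambda$ is large, some path on $[t_0,t_0+\tau]$ leads from $\UU(v,k)$ to $\UU(v+\tau\dot v,k+\tau\dot k)$ with cost $O_*(\tau^2)$. The exponent does not depend on $\tau$.
\end{lemma}

\begin{proof}
Define $N=\theta\,\partial_e\theta-(\partial_s^{-1}\partial_e\theta)\,\partial_s\theta$. Integration by parts in $s$ gives
\[
\langle N\rangle=2\partial_ek,\qquad\langle\theta N\rangle=\tfrac12\partial_e\langle\theta^3\rangle.
\]
Put
\begin{align*}
\dot\theta&=-v\cdot\nabla\theta-(e\cdot\partial_ev)\theta-N+\langle N\rangle-nD_s^\alpha\theta,\\
\dot b&=-\partial_ev+(e\cdot\partial_ev)e+2(\xi\cdot\partial_ev)\xi.
\end{align*}
Then $\langle\dot\theta\rangle=0$ and $\langle\theta\dot\theta\rangle=\dot k$.

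Let $V=v+t\dot v$, and solve $\partial_t\phi+V\cdot\nabla\phi=0$ with $\phi(0)=\xi\cdot x$. For small $t$ the gradient $\nabla\phi$ is tame and close to $\xi$. Let $b$ be the projection of $e+t\dot b$ onto $(\nabla\phi)^\perp$, normalized to unit length. We have $\dot b\cdot e=0$ and $\dot b\cdot\xi=\xi\cdot\partial_ev=-e\cdot\partial_t\nabla\phi(0)$. Therefore $b(0)=e$ and $\partial_tb(0)=\dot b$.

Set
\begin{gather*}
W=(\theta+t\dot\theta)b,\qquad\mathcal A=\frac{\partial_s^{-1}W\times\nabla\phi}{|\nabla\phi|^2},\\
u=V+\lambda^{-1}\curl[\mathcal A(x,\lambda\phi,t)]=\big(V+W+\lambda^{-1}\curl_x\mathcal A\big)(x,\lambda\phi,t).
\end{gather*}
Then $(\partial_t+u\cdot\nabla)(\lambda\phi)$ is the value at $s=\lambda\phi$ of
\[
Z:=\nabla\phi\cdot\curl_x\mathcal A=\dv_x(\mathcal A\times\nabla\phi)=-\partial_s^{-1}\dv_xW.
\]
Use the pressure $p+\lambda^{-1}q(x,\lambda\phi)$, where
\[
\nabla p=(\PP-I)\dv(v\otimes v+2k\,e\otimes e),\qquad q=-2(\xi\cdot\partial_ev)\,\partial_s^{-1}\theta.
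\]
Write $U=V+W$. By the chain rule and Lemma \ref{lem-frac} in Appendix \ref{app-2}, the residual of $u$ is $H(x,\lambda\phi,t)+O_*(\lambda^{-1/6})$, where
\[
H=\partial_tU+U\cdot\nabla_xU+Z\partial_sU+\nabla p+\partial_sq\,\nabla\phi+D^\alpha V+n|\nabla\phi|^\alpha D_s^\alpha W-f(t_0+t).
\]
At $t=0$, the mean of $H$ in $s$ vanishes by the definitions of $\dot v$ and $p$. The rest of $H$ at $t=0$ is
\[
\big(\dot\theta+v\cdot\nabla\theta+N-\langle N\rangle+nD_s^\alpha\theta\big)e+\theta(\dot b+\partial_ev)+\partial_sq\,\xi=0.
\]
Since $H$ is tame, $H=O_*(t)$. Following $u$ for a time at most $\tau$ therefore costs $O_*(\tau^2)$ when $\lambda$ is large. At time $t$ the wave $(\theta+t\dot\theta,\phi,b)$ has energy density $k+t\dot k+O_*(t^2)$.

The path now has three parts. First reset $\UU(v,k)$ to $v+\theta(x,\lambda\xi\cdot x)e$. Then follow $u$. Finally reset the wave to the form $\UU$. Use tolerance $\tau^2$ for both resets. Regarding the stopping time of $u$ as an index, we see that their durations do not depend on it. So we can make the total duration exactly $\tau$. The resets shift time by $O_*(1/\lambda)\le\tau^2$, and \eqref{Ulip} completes the proof.
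\end{proof}

The term $\langle\theta^3\rangle$ is an energy flux. A concentrated profile makes it as large as we wish at fixed energy.

\begin{lemma}\label{lem-move}
Let $k^0,k^1$ be densities with $\int k^0=\int k^1$, and let $\delta$ be a tolerance. If $\lambda$ is large, then on any time interval of length $\delta$ some path leads from $\UU(v,k^0)$ to $\UU(v,k^1)$ with cost $O_*(\delta^{1/2})$. The exponent does not depend on $\delta$.
\end{lemma}

\begin{proof}
Let $F=\delta^{-1}\nabla\Delta^{-1}(k^0-k^1)$. Divide the interval into steps of small length $\tau$, with $\delta/\tau$ a multiple of three. Let $i=i(l)$ run cyclically through $1,2,3$, and put
\[
k_0=k^0,\qquad k_{l+1}=k_l-3\tau\,\partial_iF_i\quad\text{(no summation)}.
\]
Every third $k_l$ is a convex combination of $k^0$ and $k^1$, and the last is $k^1$. So the $k_l$ are densities, with exponents independent of $\delta$ and $\tau$.

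Fix $\psi\in C_c^\infty(-1,1)$ with $\int\psi=0$, $\int\psi^2=2\pi$ and $\int\psi^3=2\pi c>0$. For $M\ge1$ let $\psi_M$ be the periodization of $M\psi(M^2s)$. Then $\langle\psi_M^2\rangle=1$ and $\langle\psi_M^3\rangle=cM$. In step $l$ take
\[
\theta=\sqrt{k_l(1+\varrho)}\,\psi_M(s)-\sqrt{k_l(1-\varrho)}\,\psi_M(s-\pi),
\]
where $\varrho(x)$ solves
\[
(1+\varrho)^{3/2}-(1-\varrho)^{3/2}=\frac{6F_i}{cMk_l^{3/2}}.
\]
For a suitable $M=O_*(1/\delta)$ this equation has a tame solution with $|\varrho|\le1/2$. We have $\langle\theta^2\rangle=2k_l$ and $\langle\theta^3\rangle=6F_i$. By interpolation, $\langle\theta D_s^\alpha\theta\rangle\le Ck_lM^{2\alpha}=O_*(\delta^{-1/2})$.

Apply Lemma \ref{lem-step} with $e=\mathbf e_i$. It gives $\dot v=O_*(1)$ and $\dot k=-3\partial_iF_i+O_*(\delta^{-1/2})$, with exponents independent of $\delta$. After the step we jump to $\UU(v,k_{l+1})$, at cost $O_*(\tau\delta^{-1/2})$. These jumps add up to $O_*(\delta^{1/2})$. The steps themselves cost $O_*(\tau)$ in total, with an exponent that depends on $\delta$ but not on $\tau$. This is less than $\delta$ for small $\tau$.
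\end{proof}

\subsection{Completion of the proof}

Take $v,c_j,K,G,\gamma$ from Lemma \ref{lem-model}. Divide $[0,T]$ into intervals whose length $\tau$ is a small tolerance. On each interval $[t,t+\tau]$ we construct a path from $\UU(v(t),K(t))$ to $\UU(v(t+\tau),K(t+\tau))$.

With all quantities evaluated at time $t$, put
\[
k_j=\frac{Kc_j}{\int c_j},\qquad\tau_j=(\tau-7\tau^4)\frac{\int c_j}{2K}.
\]
Then $\sum\tau_j=\tau-7\tau^4$ and $2\tau_jk_j=(\tau-7\tau^4)c_j$. Let $\dot v_j,\dot k_j$ be given by Lemma \ref{lem-step} for the state $(v,k_j)$, with $e=d_j$ and $\theta=2\sqrt{k_j}\sin s$. Then
\[
\dot K_j:=\int\dot k_j=-2\int k_j\,d_j\cdot\partial_{d_j}v-2nK.
\]
Put $v^j=v+\sum_{i\le j}\tau_i\dot v_i$ and $K^j=K+\sum_{i\le j}\tau_i\dot K_i$.

Suppose that we have reached $\UU(v^{j-1},k)$ with $\int k=K^{j-1}$. Use Lemma \ref{lem-move}, with $\delta=\tau^4$, to change $k$ into $\tilde k_j=K^{j-1}k_j/K$. Then apply Lemma \ref{lem-step} for time $\tau_j$, with direction $d_j$ and a sinusoidal profile. Since $(v^{j-1},\tilde k_j)=(v,k_j)+O_*(\tau)$ in every $C^m$, we arrive at $\UU(v^j,\tilde k_j+\tau_j\dot k_j)$ with cost $O_*(\tau^2)$. The new density has integral $K^j$.

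After six such steps, use Lemma \ref{lem-move} once more to make the density constant. The total duration is $\tau$. By the definitions of $G$ and $\gamma$,
\[
v^6=v(t+\tau)-\tau G(t)+O_*(\tau^2),\qquad K^6=K(t+\tau)-\tau\gamma(t)+O_*(\tau^2).
\]
By \eqref{Ulip}, the cost on $[t,t+\tau]$ is at most
\[
\tau\|G(t)\|+C\tau|\gamma(t)|/\sqrt{K(t)}+O_*(\tau^2).
\]
The states that occur here are explicit functions of $v(t)$, $c_j(t)$ and $f(t)$. So the exponents are the same on all intervals and do not depend on $\tau$.

The functions $\|G\|$ and $|\gamma|/\sqrt K$ have tame Lipschitz constants. Hence the sum over all intervals is at most $C\int_0^T(\|G\|+|\gamma|/\sqrt K)\dd t+O_*(\tau)$. Take $\tau$ small. By Lemma \ref{lem-model} we obtain a path $u$ on $[0,T]$ that starts from $u_0$ and has cost at most $C/n$.

The exponents in Lemma \ref{lem-model} are absolute, and therefore so are all the later ones. The conditions on $\lambda$ thus reduce to $\lambda\ge n^A$ for one absolute constant $A$. They hold for $\alpha<\alpha_0:=\min\{1/4,1/A\}$. For such $\alpha$, choose $\lambda$ so that $C/n<\varepsilon/2$.

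It remains to remove the jumps. Extend $u$ by $u_0$ for $t<0$. Convolve it in time with a smooth probability density supported in $(0,\eta)$. The result $u^\eta$ is smooth, and $u^\eta(0)=u_0$. Let $\mathcal G(u)=\PP(u\cdot\nabla u)+D^\alpha u-f$ on $[0,T]$, extended by zero for $t<0$. The $L^2$-valued measure $\partial_tu+\mathcal G(u)$ has total variation less than $\varepsilon/2$, and convolution does not increase it. Both $\mathcal G(u^\eta)$ and $\mathcal G(u)^\eta$ tend to $\mathcal G(u)$ in $L^1L^2$ as $\eta\to0$. So $u^\eta$ has the required properties for small $\eta$. \qed

\section{Proof of the Main Theorems}

\subsection{Proof of Proposition \ref{prop-stab}}

Let $z=u-V$. Let $(r,\rho)$ now denote the errors of $V$ minus those of $u$, the latter being zero for a Leray--Hopf solution. The process $u$ is a continuous semimartingale in some $H^{-m}$, and $V$ is one in $H^m$. So It\^o's product rule applies to $\langle u,V\rangle$. Combine it with It\^o's formula for $\|V\|^2$ and with \eqref{EI}. If $u$ is regular, use It\^o's formula for $\|u\|^2$ in place of \eqref{EI}. The It\^o corrections cancel against the quadratic variations, because $\LL_\sigma$ is skew-symmetric. What remains is
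\begin{align*}
\tfrac12\|z(t)\|^2&+\int_0^t\|D^{\alpha/2}z\|^2\dd s\le\tfrac12\|z(0)\|^2-\mathcal M_t\\
&+\int_0^t\Big(-\langle z\cdot\nabla V,z\rangle-\langle r,z\rangle-\langle\LL_\sigma z,\rho\rangle+\tfrac12\|\rho\|^2\Big)\dd s,
\end{align*}
where $\mathcal M_t=\int_0^t\langle z,\rho\rangle\dd B_s$.

For $\alpha\ge2$ we have $\|z\|_{H^1}^2\le2\|z\|^2+\|D^{\alpha/2}z\|^2$, and
\begin{gather*}
|\langle z\cdot\nabla V,z\rangle|=|\langle z\cdot\nabla z,V\rangle|\le C\|V\|_6\|z\|^{1/2}\|z\|_{H^1}^{3/2},\\
|\langle\LL_\sigma z,\rho\rangle|\le\|\sigma\|_\infty\|\rho\|\,\|z\|_{H^1}.
\end{gather*}
For $\alpha<2$ we only need $|\langle z\cdot\nabla V,z\rangle|\le\|\nabla V\|_\infty\|z\|^2$.

We may assume that the initial errors are less than $\delta$. Stop at the first time $t$ at which $\mathsf N(V)$, computed on $[0,t]$, reaches $M$, or one of $\err(V)$, $\err(u)$, computed on $[0,t]$, reaches $\delta$. Up to this time, Young's and Gronwall's inequalities give
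\[
\|z\|_{\mathcal E}^2\le C_M\big(\delta^2+\sup|\mathcal M|\big).
\]
By the Burkholder--Davis--Gundy inequality, $\E\sup|\mathcal M|\le C\delta\,\E\|z\|_{\mathcal E}$. After the usual localization we conclude that $\E\|z\|_{\mathcal E}^2\le C_M\delta^2$ up to the stopping time. Chebyshev's inequality proves the claim for small $\delta$. \qed

\subsection{Proof of Theorems \ref{Thm-noise} and \ref{Thm-force}}

Let $\mathcal O_\varepsilon$ be the set of data $(u_0,f,\sigma)$ for which there are a regular process $V$ and a number $M$ with
\begin{equation}\label{O}
\mathbb P\big(\mathsf N(V)<M,\ \err(V)<\delta(M,\varepsilon)\big)>1-\varepsilon.
\end{equation}

\medskip\noindent{\bf Step 1: $\mathcal O_\varepsilon$ is open.}
Keep $V$ fixed and pass to data $(\tilde u_0,\tilde f,\tilde\sigma)$. Then $r_1$, $r_2$ and $\rho$ change by
\[
f-\tilde f,\qquad\tfrac12(\LL_\sigma^2-\LL_{\tilde\sigma}^2)V,\qquad\LL_{\sigma-\tilde\sigma}V.
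\]
The last two are bounded, in $L^2H^{-1}$ and $L^4L^2$ respectively, by
\[
\big(1+\|\sigma\|_{L^4C}+\|\tilde\sigma\|_{L^4C}\big)\,\|\sigma-\tilde\sigma\|_{L^4C}\,\sup_t\|\nabla V\|.
\]
So $\mathsf N(V)$ and $\err(V)$ depend continuously in probability on the data. The strict inequalities in \eqref{O} therefore persist nearby.

\medskip\noindent{\bf Step 2: the problem is well posed on $\mathcal O=\bigcap_m\mathcal O_{1/m}$.}
Fix data in $\mathcal O$. Let $V_m,M_m$ satisfy \eqref{O} with $\varepsilon=1/m$. Then $\err(V_m)\to0$ in probability. Proposition \ref{prop-stab} gives
\[
\limsup_{l\to\infty}\mathbb P\big(\|V_l-V_m\|_{\mathcal E}>1/m\big)\le2/m.
\]
So $V_m$ converges in $\mathcal E$, in probability, to an adapted process $u$. This convergence lets us pass to the limit in the weak form of \eqref{errors}. It also lets us pass to the limit in It\^o's formula
\[
\tfrac12{\rm d}\|V\|^2+\|D^{\alpha/2}V\|^2\dd t=\Big(\langle f+r,V\rangle+\langle\LL_\sigma V,\rho\rangle+\tfrac12\|\rho\|^2\Big)\dd t+\langle V,\rho\rangle\dd B.
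\]
Thus $u$ is a Leray--Hopf solution with equality in \eqref{EI}.

Let $u_l$ be Leray--Hopf solutions whose data converge to the given ones. By Step 1, for fixed $m$ and large $l$, the pair $V_m,M_m$ satisfies \eqref{O} for the data of $u_l$. Proposition \ref{prop-stab} then gives $\mathbb P(\|u_l-V_m\|_{\mathcal E}>1/m)\le2/m$. Hence $u_l\to u$ in $\mathcal E$ in probability. A constant sequence of data gives uniqueness.

\medskip\noindent{\bf Step 3: density.}
Let $\alpha\ge2$ and fix $(u_0,f)$. Given $\sigma_0$ and $0<\varepsilon'\le\varepsilon$, apply Proposition \ref{prop-noise} with $\varepsilon'$, and then take $\delta=\delta(M,\varepsilon)$. This shows that the open set $\{\sigma:(u_0,f,\sigma)\in\mathcal O_\varepsilon\}$ is dense in $\Sigma$. Baire's theorem and Step 2 prove Theorem \ref{Thm-noise}.

Let $\alpha<\alpha_0$. Smooth forces are dense in $\mathcal F$, so Proposition \ref{prop-force} proves part (1) of Theorem \ref{Thm-force}. Data with a smooth solution $V$ lie in $\mathcal O$, because $\err(V)=0$ and $\mathsf N(V)<\infty$. Hence the $G_\delta$ set $\mathcal O$ is dense in $\{u_0\}\times\mathcal F$ for each smooth $u_0$. It is therefore also dense in $L^2_{\rm div}\times\mathcal F$. Step 2 gives the remaining assertions. \qed

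\section{Appendix}

\subsection{Proof of Lemma \ref{lem-rearr}}\label{app-1}

(1) Cut $\T^2$ into $m^2$ equal squares, where $m$ is even, large and tame. Replace each $\vartheta_i$ by its averages over $2\times2$ blocks of squares, with error at most $\varepsilon/4$. Matching the values in increasing order gives a permutation of the squares that carries the first step function to within $\omega+\varepsilon/2$ of the second. Since values are repeated, we may take this permutation to be even.

Call a cyclic translation of one row, or of one column, a \emph{shift}. The commutator of a row shift and a column shift is a $3$-cycle. Every $3$-cycle on a \emph{corner} arises in this way. By a corner we mean two squares in one row and a third square in the column of one of them.

Any three squares can be moved to a corner by at most three shifts:
\begin{itemize}
\item If exactly two share a row, shift the row of the third.
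\item If all three share a row, one column shift leads to the first case.
\item If they lie in different rows, shift a row if necessary so that one of them is alone in its column. A shift of that column leads to the first case.
\end{itemize}
So every $3$-cycle is a product of at most ten shifts, and our permutation is a product of at most $10m^2$ shifts.

Multiply the first step function by the same cut-off in each square. Take it tame, with values in $[0,1]$, zero near the edges, and equal to one outside margins so thin that the error is at most $\varepsilon/4$. The result has mean zero.

A row shift is produced by a shear flow that is constant on the supports of the cut-offs in that row, and zero on the supports in all other rows. We adjust it between the supports to have mean zero, and switch it on and off smoothly. Column shifts are produced in the same way. These flows translate the pieces of $\vartheta$ rigidly, so $\vartheta$ and $Z$ are tame. Rescaling time to $[0,1]$ proves (1).

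(2) Let $\xi_1^*,\xi_2^*$ be the basis of $e^\perp$ dual to $\xi_1,\xi_2$. For a small tolerance $\eta$ and $0\le t\le1/\eta$, put
\[
U=\vartheta(y,\eta t)\,e+\eta\sum_iZ_i(y,\eta t)\,\xi_i^*.
\]
This field is divergence-free, has mean zero, and is periodic under $2\pi\xi_1^*$, $2\pi\xi_2^*$ and $e$. The component of $\partial_tU+U\cdot\nabla U$ along $e$ vanishes, and the other components are $O_*(\eta^2)$. So the cost is at most $\omega+2\varepsilon+O_*(\eta)$. \qed

\subsection{The fractional Laplacian of a wave}\label{app-2}

\begin{lemma}\label{lem-frac}
Let $\alpha\le1/4$. Let $W(x,s)$ be tame with $\langle W\rangle=0$, and let $\nabla\phi$ be tame with $|\nabla\phi|\ge1/2$. Then
\[
D^\alpha[W(x,\lambda\phi)]=\lambda^\alpha|\nabla\phi|^\alpha(D_s^\alpha W)(x,\lambda\phi)+O_*(\lambda^{-1/6}).
\]
\end{lemma}

\begin{proof}
Fix $x$, and put
\[
g(z)=W(x+z,\lambda\phi(x+z)),\qquad g_0(z)=W(x,\lambda\phi(x)+\lambda\nabla\phi(x)\cdot z).
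\]
Since $g(0)=g_0(0)$, the difference to be estimated is
\[
D^\alpha g(0)-D^\alpha g_0(0)=c_\alpha\int_{\R^3}\frac{g_0(z)-g(z)}{|z|^{3+\alpha}}\dd z.
\]
Split the integral smoothly at $|z|=\lambda^{-2/3}$. In the inner region $g-g_0=O_*(|z|+\lambda|z|^2)=O_*(\lambda^{1/3}|z|)$. This contributes $O_*(\lambda^{(2\alpha-1)/3})$.

In the outer region we use $\langle W\rangle=0$. Each of $g$ and $g_0$ has the form $\lambda^{-1}(\dv G_1+G_2)$ with $G_1,G_2=O_*(1)$. Here $G_1$ is $\partial_s^{-1}W\otimes\nabla\phi/|\nabla\phi|^2$, evaluated at the same arguments. One integration by parts gives the bound $O_*(\lambda^{-1}\lambda^{2(1+\alpha)/3})=O_*(\lambda^{(2\alpha-1)/3})$. Finally, $(2\alpha-1)/3\le-1/6$.
\end{proof}

\end{document}
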